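\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\theoremstyle{plain}
\newtheorem*{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{\tfrac{i}{2}\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\parskip=\medskipamount

\begin{document}
\title{K\"ahler manifolds of negative curvature which cannot be pinched}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS subject classification: 32Q05, 53C20, 53C55}

\begin{abstract}
For any $n\ge 2$ and $C\ge 1$, we exhibit a compact K\"ahler manifold of complex dimension $n$ and negative sectional curvature which carries no Riemannian metric with curvature in $[-C,-1]$.
\end{abstract}

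\maketitle

\section{Introduction}

After rescaling, a metric of negative sectional curvature on a closed manifold $X$ has its curvature in some interval $[-C,-1]$. The pinching problem asks how small $C$ can be made by changing the metric. We allow the manifold to change a little as well, and we define
\[
\Pin(X)=\inf C,
\]
where the infimum is taken over all closed Riemannian manifolds with curvature in $[-C,-1]$ which are homotopy equivalent to a finite cover of $X$.

For negatively curved locally symmetric spaces one has $\Pin(X)\le 4$. Gromov and Thurston \cite{GT87} discovered that in every real dimension at least four, and for every $C$, there are closed negatively curved manifolds without any metric of curvature in $[-C,-1]$. Their examples are branched covers of real hyperbolic manifolds, so by \cite{CT89} they are not homotopy equivalent to K\"ahler manifolds.

Compact K\"ahler manifolds of negative curvature and complex dimension $n\ge2$ are much harder to come by. Apart from ball quotients, the classical examples are those of Mostow and Siu \cite{MS80}, Zheng \cite{Zh96,Zh99}, Deraux \cite{De05}, and Stover and Toledo \cite{ST22}. What is known about their pinching concerns constants close to $4$. By Hern\'andez \cite{He91} and Yau and Zheng \cite{YZ91}, a compact K\"ahler manifold with a Riemannian metric of curvature in $[-4,-1]$ is a ball quotient. Deraux and Seshadri \cite{DS11} showed that a \emph{K\"ahler} metric with $C$ close to $4$ forces the ratios of Chern numbers to be close to those of the ball. On the other hand, Minemyer \cite{Mi23} found \emph{Riemannian} metrics with $C$ arbitrarily close to $4$ on Stover--Toledo manifolds whose branch divisor has a sufficiently wide collar.

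These results do not decide whether the theorem of Gromov and Thurston has a K\"ahler analogue, or whether a single constant $C(n)$ works for all negatively curved compact K\"ahler manifolds of dimension $n$. We answer this question in every dimension.

\begin{theo}
For every $n\ge 2$ and every $C\ge 1$ there is a compact K\"ahler manifold $X$ of complex dimension $n$ and negative sectional curvature with $\Pin(X)>C$. In particular, no Riemannian metric on $X$, K\"ahler or not, has curvature in $[-C,-1]$.
\end{theo}

The proof gives explicit rates. If $n\ge3$, then for every prime $p\ge5$ we find a quotient $X$ of a compact ball quotient by a complex reflection of order $p$ such that
\[
\Pin(X)\ge c(n)\,p .
\]
If $n=2$, the examples are Hirzebruch's Kummer covers $X_m$ of the plane, branched along the complete quadrilateral, with exponent $m$ divisible by $5$. They satisfy
\[
\Pin(X_m)\ge c\,(\log m)^{2/3}.
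\]
All our K\"ahler metrics have very strongly negative curvature in the sense of Siu \cite{Siu80}. At the end of the article we show in addition that the Riemannian and the K\"ahler pinching problems on one and the same manifold can have arbitrarily different answers.

\noindent
{\bf Relation to earlier work.}
Our local model is an instance of Calabi's ansatz \cite{Ca79}, written in the momentum coordinate of \cite{HwS02}. Guenancia and Hamenst\"adt \cite{GH25} describe invariant K\"ahler metrics near a totally geodesic divisor by one function of one variable, and they glue such a model into an arithmetic ball quotient along a wide collar. We use the same gluing scheme. In \cite{MS80,Zh96,GH25} a cone angle larger than $2\pi$ is removed. For $n\ge3$ we have to remove a very small cone angle instead, which is closer to the cusp closing of Hummel and Schroeder \cite{HS96}.

Both of our obstructions rely on the straightening of simplices and on the Gromov norm \cite{Gr82}. That pinching restricts Pontryagin classes was shown, for manifolds with a fixed fundamental group, by Belegradek \cite{Be01}. The idea of using many hypersurfaces of controlled volume with a common boundary is due to Gromov and Thurston \cite{GT87}. Negatively curved K\"ahler metrics on branched covers such as $X_m$ are due to Zheng \cite{Zh96,Zh99}; we include a short proof of the case we need.

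\noindent
{\bf Strategy of proof.}
Let $B\subset\mathbb C^n$ be the unit ball, with its metric $\omega_B$ of holomorphic sectional curvature $-4$, and let $B_0\subset B$ be a totally geodesic complex hypersurface.

\emph{Step 1. Opening a cone angle.}

\noindent
The quotient of $B$ by the reflection of order $p$ in $B_0$ is smooth, and $\omega_B$ induces on it a metric with cone angle $2\pi/p$. In Theorem~\ref{model} we replace this metric, in a bounded neighborhood of the divisor, by a smooth K\"ahler metric of negative curvature.

\emph{Step 2. Finding reflections with distant mirrors.}

\noindent
We adjoin a reflection of order $p$ to a deep congruence subgroup of a lattice defined over the $p$-th cyclotomic field. All nontrivial torsion elements of the resulting group are reflections, and their mirrors are far apart. The quotient $X$ is a manifold into which the model can be glued, see Theorem~\ref{quotient}.

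\emph{Step 3. Bounding the first Pontryagin class.}

\noindent
Passing to the quotient raises the normal bundle of the mirror to the power $p$. If $n\ge3$, this makes $p_1(X)$ large on a complex surface inside the mirror, compared with the simplicial volume of that surface. By Proposition~\ref{pontryagin}, this rules out a uniform pinching.

\emph{Step 4. Counting fibers on surfaces.}

\noindent
For $n=2$ the mirror contains no such surface. The surface $X_m$ fibers over a Fermat curve. Over the universal cover of this curve, the number of singular fibers which can be reached from a given one by a chain of controlled size grows exponentially, at a rate which tends to infinity with $m$. Proposition~\ref{growth} bounds this rate in terms of the pinching.

\section{A model metric near a totally geodesic divisor}\label{sec:model}

For a K\"ahler form $\omega=\ddb\Psi$ we put $g_{\alpha\bar\beta}=\Psi_{\alpha\bar\beta}$ and
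\begin{equation}\label{curv}
R_{\alpha\bar\beta\gamma\bar\delta}=-\Psi_{\alpha\bar\beta\gamma\bar\delta}+g^{\mu\bar\nu}\,\Psi_{\alpha\gamma\bar\nu}\,\Psi_{\mu\bar\beta\bar\delta}.
\end{equation}
On Hermitian matrices $\xi$ we consider the quadratic form
\[
Q(\xi)=-\sum R_{\alpha\bar\beta\gamma\bar\delta}\,\xi^{\alpha\bar\beta}\xi^{\gamma\bar\delta}.
\]
The curvature is \emph{very strongly negative} if $Q$ is positive definite. This implies that the sectional curvature is negative. Indeed, if two real vectors have $(1,0)$-parts $x,y$, then the curvature of the plane they span is a positive multiple of $-Q(\xi)$, where $\xi^{\alpha\bar\beta}=i(x^\alpha\bar y^\beta-y^\alpha\bar x^\beta)\neq0$.

Write the points of $B$ as $(z,w)\in\mathbb C\times\mathbb C^{n-1}$, let $B_0=\{z=0\}$, and let $H$ be the stabilizer of $B_0$ in ${\rm PU}(n,1)$. This section is devoted to the following statement.

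\begin{theorem}\label{model}
For every integer $p\ge2$ there are a number $R(p)>0$ and an $H$-invariant K\"ahler metric $\omega_p$ on $B\setminus B_0$ with the following properties.
\begin{enumerate}
\item We have $\omega_p=\omega_B$ at distance at least $R(p)$ from $B_0$.
\item The metric $\omega_p$ is the pull-back, under $(z,w)\mapsto(z^p,w)$, of a smooth K\"ahler metric of very strongly negative curvature on the domain $\{|y|^{2/p}+|w|^2<1\}$.
\end{enumerate}
\end{theorem}

\subsection{The curvature of an invariant metric}

Put
\[
P(w)=-\log(1-|w|^2),\qquad s=\log|z|^2+P(w)\in(-\infty,0).
\]
Then $e^s=\tanh^2d(\cdot,B_0)$. Both $s$ and $\ddb P$ are $H$-invariant, the latter being the pull-back of the metric of $B_0$ by the orthogonal projection.

Let $\Phi$ be a smooth function on $(-\infty,0)$ such that $\tau=1+\Phi'$ and $\varphi=\Phi''$ are positive, and set
\[
\omega_\Phi=\ddb\big(P+\Phi(s)\big).
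\]
We regard $\varphi$ as a function of $\tau$. The metric $\omega_B$ corresponds to $\Phi=-\log(1-e^s)$, that is, to $\tau=\cosh^2d(\cdot,B_0)$ and $\varphi=\tau(\tau-1)$.

\begin{lemma}\label{abc}
Define
\[
a=\frac{\tau+\varphi}{\tau^2},\qquad b=\frac{d}{d\tau}\Big(\frac{\varphi}{\tau}\Big),\qquad c=\frac{d^2\varphi}{d\tau^2}.
\]
The form $\omega_\Phi$ is a K\"ahler metric on $B\setminus B_0$. In a suitable unitary frame, for $\xi=\left(\begin{smallmatrix}\delta&\beta^*\\ \beta&A\end{smallmatrix}\right)$ with $\delta\in\mathbb R$ and $\beta\in\mathbb C^{n-1}$, we have
\begin{equation}\label{Q}
Q(\xi)=a\big((\tr A)^2+\tr A^2\big)+2b\big(\delta\tr A+|\beta|^2\big)+c\,\delta^2 .
\end{equation}
In particular, $Q$ is positive definite if $b>0$ and $b^2<ac$.
\end{lemma}

\begin{proof}
By invariance it suffices to compute at $w=0$. We use $\log z$ as the coordinate with index $0$ and write $t=\log|z|^2$. Since $P=|w|^2+\frac12|w|^4+O(|w|^6)$, the potential equals
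\[
\Phi(t)+\tau|w|^2+\tfrac12(\tau+\varphi)|w|^4+O(|w|^6),
\]
with $\tau,\varphi$ evaluated at $t$. Thus at $w=0$ the metric is diagonal, with $g_{0\bar0}=\varphi$ and $g_{i\bar j}=\tau\delta_{ij}$. As $\frac d{dt}=\varphi\frac d{d\tau}$, formula \eqref{curv} gives
\begin{align*}
R_{0\bar00\bar0}&=-\varphi\,(\log\varphi)_{tt}=-\varphi^2c,\\
R_{0\bar0i\bar j}&=-\tau\,(\log\tau)_{tt}\,\delta_{ij}=-\varphi\tau\, b\,\delta_{ij},\\
R_{i\bar jk\bar l}&=-\tau^2a\,(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}).
\end{align*}
Up to the K\"ahler symmetries, all other components vanish, by invariance under $w\mapsto e^{i\theta}w$. Normalizing the frame yields \eqref{Q}. The last assertion follows since $a>0$.
\end{proof}

\subsection{Choice of the profile}

\begin{proof}[Proof of Theorem \ref{model}]
Choose a smooth function $k:[0,\infty)\to[1,p]$ with $k(0)=p$ and $|k'|<1$, which equals $1$ on some interval $[x_1,\infty)$. Put $\tau_0=\exp\int_0^\infty(k-1)$, and define $\varphi$ on $[\tau_0,\infty)$ by
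\[
\tau=\tau_0e^x,\qquad 1+\frac{\varphi}{\tau}=\exp\int_0^xk .
\]
Then $\varphi>0$ on $(\tau_0,\infty)$, and
\[
\varphi(\tau_0)=0,\qquad \frac{d\varphi}{d\tau}(\tau_0)=p,\qquad \varphi=\tau(\tau-1)\ \text{ for }\tau\ge\tau_0e^{x_1}.
\]
Hence $s=-\int_\tau^\infty d\tau/\varphi$ is a diffeomorphism from $(\tau_0,\infty)$ onto $(-\infty,0)$, and it equals $\log(1-1/\tau)$ for $\tau\ge\tau_0e^{x_1}$. Let $\Phi$ be a primitive of $\tau(s)-1$ and put $\omega_p=\omega_\Phi$. Then (1) holds, with $\cosh^2R(p)=\tau_0e^{x_1}$.

\noindent
{\bf Claim 1:} $\omega_p$ extends to a smooth K\"ahler metric in the coordinates $(y,w)$, where $y=z^p$.

\noindent
\emph{Proof of Claim 1.}
The function $e^{ps}=|y|^2(1-|w|^2)^{-p}$ is smooth in these coordinates. Since $\varphi$ has a simple zero at $\tau_0$ with derivative $p$, the difference $ps-\log(\tau-\tau_0)$ is smooth in $\tau$ up to $\tau_0$. So $\tau-\tau_0$ is a smooth function of $e^{ps}$, which vanishes at $0$ and has positive derivative there. Consequently $\Phi=(\tau_0-1)s+\Theta(e^{ps})$, where $\Theta$ is smooth and $\Theta'(0)>0$. Away from $B_0$ we obtain
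\[
\omega_p=\ddb\big(\tau_0P+\Theta(e^{ps})\big),
\]
and the right hand side is smooth and positive along $y=0$.
\hfill$\blacksquare$

\noindent
{\bf Claim 2:} The curvature of this extension is very strongly negative.

\noindent
\emph{Proof of Claim 2.}
We have $a=\tau^{-1}\exp\int_0^xk$, so that $\frac{da}{dx}=a(k-1)$ and
\[
b=ak,\qquad c=2b+\frac{db}{dx}=a(k'+k^2+k).
\]
Therefore $b>0$ and $ac-b^2=a^2(k'+k)>0$. These inequalities also hold at $x=0$, and $a,b,c$ are constant for $x\ge x_1$. By \eqref{Q} there is thus an $\eps>0$ with $Q(\xi)\ge\eps|\xi|^2$ on $B\setminus B_0$. By continuity, this bound persists along $y=0$.
\hfill$\blacksquare$

The two claims together give (2).
\end{proof}

\section{Quotients by complex reflections}\label{sec:arith}

Let $p\ge5$ be a prime, and put $\zeta=e^{2\pi i/p}$, $E=\mathbb Q(\zeta)$ and $F=E\cap\mathbb R$. The field $F$ is totally real of degree at least two. Choose a positive number $\lambda\in\mathcal O_F$ all of whose other conjugates are negative. The Hermitian form
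\[
h(v,v)=-\lambda|v_0|^2+|v_1|^2+\dots+|v_n|^2
\]
on $E^{n+1}$ has signature $(n,1)$, and it is positive definite at every other real place of $F$. Hence $\Gamma={\rm U}(h)\cap{\rm GL}(n+1,\mathcal O_E)$ is a cocompact lattice in ${\rm U}(n,1)$. It acts on $B$, viewed as the space of negative lines.

Let $e_0,\dots,e_n$ be the standard basis. Let $\sigma\in\Gamma$ multiply $e_1$ by $\zeta$ and fix the other $e_j$. For $N\ge1$ put
\[
\Gamma_N=\{\gamma\in\Gamma\mid\gamma\equiv1\bmod pN\},\qquad\Lambda_N=\Gamma_N\rtimes\langle\sigma\rangle .
\]
The group $\Gamma_N$ is torsion free by Minkowski's lemma. We call $N$ \emph{admissible} if it is even and if every element of $\mathcal O_F$ congruent to $1$ modulo $N$ is a square in the completion $F_{\mathfrak p}$, for each prime $\mathfrak p$ dividing $p\lambda$. By Hensel's lemma there are arbitrarily large admissible numbers.

\begin{proposition}\label{mirrors}
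Let $N$ be admissible.
\begin{enumerate}
\item Every nontrivial element of finite order of $\Lambda_N$ acts on $B$ as a complex reflection of order $p$ in a totally geodesic complex hypersurface, called its mirror.
\item The distance $r$ between two distinct mirrors satisfies $\cosh^2r\ge N+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Such an element $\gamma$ has order $p$, and $\gamma\equiv\sigma^j\bmod pN$ for some $j$ prime to $p$. Its eigenvalues are $p$-th roots of unity. These roots remain distinct modulo a prime of $E$ above $2$, so by reducing the characteristic polynomial we see that the eigenvalues are $\zeta^j,1,\dots,1$. Thus $\Pi=(\gamma-1)/(\zeta^j-1)$ is the $h$-orthogonal projection onto a line $Ev$, that is,
\[
\Pi(x)=\frac{h(x,v)}{h(v,v)}\,v .
\]
As $\zeta^j-1$ divides $p$, the matrix $\Pi$ has entries in $\mathcal O_E$, and it is congruent modulo $N$ to the projection onto $Ee_1$. If $\Pi'$ and $v'$ belong to a second such element, it follows that
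\begin{equation}\label{t}
t=\tr(\Pi\Pi')=\frac{|h(v,v')|^2}{h(v,v)\,h(v',v')}\in1+N\mathcal O_F .
\end{equation}
By the Cauchy--Schwarz inequality, the image of $t$ under any nonidentical embedding of $F$ lies in $(0,1]$.

To prove (1) we must show that $h(v,v)>0$, since otherwise $\gamma$ would have an isolated fixed point. Take $v'=e_1$, so that $t=|v_1|^2/h(v,v)$. We claim that $t$ is a local norm from $E$ at every place of $F$ other than the identical embedding. This is clear at the other real places and at the primes which split in $E$. At the primes dividing $p\lambda$ it holds by admissibility.

At each of the remaining primes, the extension is inert and the local lattice is unimodular for $h$. Scale $v$ to be primitive in this lattice, and pick a lattice vector $x$ with $h(x,v)=1$. Since $\Pi(x)=v/h(v,v)$ is integral, $h(v,v)$ is a unit. Units are norms in an unramified extension, so the claim holds there as well. By Hilbert reciprocity, $t$ is a norm at the one remaining place. Therefore $t>0$, and so $h(v,v)>0$.

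For (2), suppose that $v$ and $v'$ are not proportional. Then $t\neq1$, by the equality case of the Cauchy--Schwarz inequality at a definite place. By \eqref{t}, the product of the conjugates of $t-1$ has absolute value at least $N$. The nonidentical embeddings contribute factors of absolute value at most $1$, so $|t-1|\ge N$. Since $t>0$ by (1), we get $t\ge N+1$. Finally, when $t>1$ the mirrors are disjoint, and their distance $r$ is given by $\cosh^2r=t$.
\end{proof}

\begin{theorem}\label{quotient}
If $N$ is admissible and sufficiently large, then $X=\Lambda_N\backslash B$ is a compact complex manifold which has a K\"ahler metric of very strongly negative curvature. If $n\ge3$, there are a compact ball quotient surface $Z$ and a holomorphic map $\iota:Z\to X$ with
\[
\langle p_1(X),\iota_*[Z]\rangle=\frac{n+p^2}{3}\,\chi(Z).
\]
\end{theorem}

\begin{proof}
The stabilizer in $\Lambda_N$ of a point of $B$ is finite, so it embeds in $\Lambda_N/\Gamma_N=\mathbb Z/p$. By Proposition~\ref{mirrors} it is trivial or generated by a reflection. Hence $X$ is a manifold, and near a mirror the projection $B\to X$ has the form $(z,w)\mapsto(z^p,w)$.

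Take $N$ so large that distinct mirrors are at distance greater than $2R(p)$. On the $R(p)$-neighborhood of each mirror, replace $\omega_B$ by the image of $\omega_p$ under an automorphism of $B$ which carries $B_0$ to that mirror. By $H$-invariance the result does not depend on the automorphism, so it is $\Lambda_N$-invariant. By Theorem~\ref{model} it descends to the required metric on $X$.

Now let $n\ge3$. The span of $e_0,e_2,e_3$ defines a two-dimensional ball $B'$ in the mirror of $\sigma$. The elements of $\Gamma_N$ which fix all the other $e_j$ form a congruence subgroup for the restriction of $h$ to this span. It acts freely and cocompactly on $B'$; let $Z$ be the quotient.

Let $L$ be the line bundle on $Z$ induced by the tautological bundle, and put $\eta=c_1(L)\in H^2(Z,\mathbb R)$. Then $c(T_Z)=(1-\eta)^3$. So $\chi(Z)=3\eta^2[Z]$ and $p_1(T_Z)=c_1^2-2c_2=3\eta^2$. The normal bundle of $B'$ in $B$ descends to a sum of $n-2$ copies of $L^{-1}$, one for each fixed vector $e_j$. In $X$ the coordinate in the direction of $e_1$ is replaced by its $p$-th power. Therefore
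\[
\iota^*T_X=T_Z\oplus(L^{-1})^{\oplus(n-3)}\oplus L^{-p},
\]
and $\iota^*p_1(X)=\big(3+(n-3)+p^2\big)\eta^2$.
\end{proof}

\section{Two obstructions to pinching}\label{sec:obstr}

In this section $X$ is a closed manifold of real dimension $2n\ge4$ which admits a metric of negative curvature, and $c_1,c_2,\dots$ denote positive constants which only depend on $n$. We write $|\cdot|_1$ for the $\ell^1$-norm of a real singular chain. The Gromov norm $\|\beta\|$ of a homology class is the infimum of the $\ell^1$-norms of the cycles representing it. It does not increase under continuous maps. We use two classical facts about a closed Riemannian manifold $M$ of dimension at most $2n$.
\begin{enumerate}
\item[(A)] If the curvature is at most $-1$, then geodesic straightening is a chain map which is chain homotopic to the identity, does not increase $|\cdot|_1$, and lifts equivariantly to all covers. A straight $k$-simplex with $k\ge2$ has volume at most $\pi/(k-1)!$. See \cite[\S1.2]{Gr82} and \cite{IY82}.
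\item[(B)] If the curvature is at least $-C$, then for every $\beta\in H_k(M,\mathbb R)$ there is a smooth closed $k$-form $\alpha$ of comass at most $1$ with $\langle\alpha,\beta\rangle\ge c_1C^{-k/2}\|\beta\|$. This is Gromov's bound for $\|\beta\|$ in terms of the mass of $\beta$ \cite[\S2.5]{Gr82}, combined with the duality between mass and comass \cite{Fe74}.
\end{enumerate}

\subsection{The first Pontryagin class}

\begin{proposition}\label{pontryagin}
If $n\ge3$, then every $\beta\in H_4(X,\mathbb R)$ satisfies
\[
|\langle p_1(X),\beta\rangle|\le c_2\Pin(X)^2\,\|\beta\|.
\]
\end{proposition}

\begin{proof}
Let $M$ have curvature in $[-C,-1]$ and be homotopy equivalent to a finite cover of $X$. We have to prove the inequality with $C$ in place of $\Pin(X)$. The transfer to a cover of degree $e$ multiplies the left hand side by $e$, and it multiplies $\|\beta\|$ by at most $e$. So we may assume that $M$ is homotopy equivalent to $X$. Since $2n\ge5$, the equivalence is homotopic to a homeomorphism \cite{FJ93}, and therefore it preserves rational Pontryagin classes \cite{No65}. So we may assume that $X=M$.

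The curvature tensor has norm at most $c_3C$, hence the Chern--Weil form of $p_1$ has comass at most $c_4C^2$. It remains to integrate this form over straight cycles representing $\beta$ and to apply (A).
\end{proof}

\subsection{The growth of homologous translates}

\begin{proposition}\label{growth}
Let $\widehat X\to X$ be a connected regular cover with deck group $G$. Let $z$ be a real $2$-cycle in $\widehat X$ whose image in $H_2(X,\mathbb R)$ has Gromov norm at least $\nu>0$. Suppose that there are numbers $A,A',\eps>0$ and $q>1$, and subsets $S_k\subset G$ for $k\ge1$, such that
\begin{enumerate}
\item $S_k$ has at least $\eps q^k$ elements;
\item for $g\in S_k$ there is a chain $W$ with $\partial W=gz-z$ and $|W|_1\le Ak+A'$.
\end{enumerate}
Then $\Pin(X)^{3/2}\ge c_5\,\nu\log q/A$.
\end{proposition}

\begin{proof}
The hypotheses are preserved by homotopy equivalences. Let us check that they also pass to a finite cover $X'\to X$, with the same $q$ and with $\nu/A$ divided by $2$.

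The subgroup $\pi_1(X')\cap\pi_1(\widehat X)$ defines a regular cover of $X'$, whose deck group $G'$ has finite index in $G$. It is also a cover of $\widehat X$, of some finite degree $e$. The transfer of $z$ has image of norm at least $e\nu$ in $H_2(X',\mathbb R)$, as one sees by projecting to $X$. Choose $g_0\in S_k$ whose coset $g_0G'$ contains at least $\eps q^k/[G:G']$ elements of $S_k$, and replace $S_k$ by $G'\cap g_0^{-1}S_k$. Since
\[
g_0^{-1}gz-z=g_0^{-1}\big((gz-z)-(g_0z-z)\big),
\]
the transfer satisfies (2) with the bound $2e(Ak+A')$.

We may thus assume that $X$ has curvature in $[-C,-1]$, and by (A) that all chains are straight. By (B) there is a closed $2$-form $\alpha$ on $X$ of comass at most $1$ whose pull-back to $\widehat X$ satisfies $\int_z\alpha\ge c_1\nu/C$. Fix $x_0\in\widehat X$ and a smooth function $\rho$ on $\widehat X$ with $|d\rho|\le2$ and $|\rho-d(x_0,\cdot)|\le1$. In what follows, $O(1)$ stands for quantities bounded independently of $g$ and $k$.

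As $|\rho(gx)-d(x_0,gx_0)|\le1+d(x_0,x)$ and $\alpha$ is $G$-invariant, we have
\[
\int_{gz-z}\rho\,\alpha=d(x_0,gx_0)\int_z\alpha+O(1).
\]
For $g\in S_k$, Stokes' theorem and (A) bound the left hand side by
\[
\Big|\int_Wd\rho\wedge\alpha\Big|\le c_6(Ak+A').
\]
Thus $S_kx_0$ lies in a ball about $x_0$ of radius $r_k=c_7\,CAk/\nu+O(1)$.

The points of the orbit $Gx_0$ are the centers of disjoint balls of a fixed volume. By Bishop's volume comparison, $S_k$ therefore has at most $O(1)\,e^{(2n-1)\sqrt C\,r_k}$ elements. Comparing with (1) and letting $k\to\infty$, we obtain $\log q\le(2n-1)\,c_7\,C^{3/2}A/\nu$.
\end{proof}

\section{The Hirzebruch--Kummer surfaces}\label{sec:surf}

Let $Y$ be the blow-up of $\mathbb P^1\times\mathbb P^1$, with coordinates $(x,y)$, at the points $(0,0)$, $(1,1)$ and $(\infty,\infty)$. Let $\Delta\subset Y$ be the union of the three exceptional curves and of the strict transforms of the curves $x\in\{0,1,\infty\}$, $y\in\{0,1,\infty\}$ and $x=y$. Equivalently, $Y$ is the plane blown up at four general points, and $\Delta$ is the preimage of the complete quadrilateral through them. For $m\ge2$, let $X_m$ be the normalization of $Y$ in the field obtained by adjoining $m$-th roots of
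\[
x,\quad1-x,\quad y,\quad1-y,\quad x-y .
\]
Hirzebruch \cite{Hi83} proved the following. The surface $X_m$ is smooth. The map $X_m\to Y$ is Galois of degree $m^5$, and it is \'etale outside $\Delta$. It has the local form $(z,w)\mapsto(z^m,w)$ over the smooth points of $\Delta$, and $(z,w)\mapsto(z^m,w^m)$ over the double points. Finally, $X_5$ is a ball quotient.

\subsection{The K\"ahler metric}

The next statement is a case of the results of Zheng \cite{Zh96,Zh99}.

\begin{proposition}\label{kummer metric}
For every $d\ge1$, the surface $X_{5d}$ has a K\"ahler metric of very strongly negative curvature.
\end{proposition}

\begin{proof}
Let $d\ge2$, and let $D_1,\dots,D_l$ be the irreducible curves in $X_5$ lying over $\Delta$. Each of them is a component of the fixed locus of a deck transformation, so it is smooth and totally geodesic for the ball metric $\omega_0$. Where two of them meet, they are tangent to the two eigenlines of an isometry, so they are orthogonal. A tubular neighborhood of $D_i$ is a disk bundle in the normal bundle, on which the circle acts by isometric rotations.

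We construct by induction orbifold K\"ahler metrics $\omega_j$ on $X_5$, of order $d$ along $D_1,\dots,D_j$. They will have very strongly negative curvature, and near each $D_i$ they will be invariant under the rotations about $D_i$. The pull-back of $\omega_l$ to $X_{5d}$ is then the desired metric.

Choose a smooth function $J>0$ on $[0,\infty)$ such that $J(r)=d^2r^{d-1}$ for $r\ge1$, and such that $\log J(|u|^2)$ has positive Laplacian on the disk $|u|<1$. Then $J$ is increasing. Let $f$ be a smooth solution of $(rf')'=J$. After adding a constant, we have $f(r)=r^d+\kappa\log r$ for $r\ge1$, with some $\kappa\in\mathbb R$. Put $\psi(r)=f(r)-r^d-\kappa\log r$.

Suppose that $\omega_{j-1}$ has been constructed. Near $D_j$, let $z$ be a linear fiber coordinate and $w$ a local uniformizing coordinate on $D_j$. By invariance, $\omega_{j-1}$ has a potential
\[
P(w)+h(w)|z|^2+|z|^4\,E(|z|^2,w)
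\]
with $P,h,E$ smooth. The function $\rho=h|z|^2$ is the squared norm which $\omega_{j-1}$ induces on the normal bundle. So it is globally defined near $D_j$, and it has the required invariance. For small $\eps>0$ define, away from $D_j$,
\[
\omega_j=\omega_{j-1}+\eps\,\ddb\,\psi\big((\rho/\eps)^{1/d}\big).
\]
This form equals $\omega_{j-1}$ where $\rho\ge\eps$. In the uniformizing coordinate $u$ given by $z=\sqrt\eps\,u^d$, it has the potential
\[
\Psi=P-\frac{\eps\kappa}{d}\log h+\eps f\big(h^{1/d}|u|^2\big)+\eps^2|u|^{4d}E\big(\eps|u|^{2d},w\big),
\]
which is smooth in $(u,w,\eps)$.

We compute over a given point of $D_j$, for $|u|\le1$; all estimates are uniform in this point. We may assume that it is $w=0$, and that
\[
P=|w|^2+O(|w|^4),\qquad h=1+\theta|w|^2+O(|w|^3).
\]
By the inductive hypothesis, $\theta>0$ and $a_0=P_{w\bar ww\bar w}(0)>0$. At $w=0$, every derivative of $\Psi$ which involves $u$ or $\bar u$ is $O(\eps)$. It is $O(\eps^2)$ if its part in the second variable is one of $\partial_w,\partial_{\bar w},\partial_w^2,\partial_{\bar w}^2$. In particular,
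\[
g_{u\bar u}=\eps J(|u|^2)+O(\eps^2),\qquad g_{u\bar w}=O(\eps^2),\qquad g_{w\bar w}=1+O(\eps),
\]
so $\omega_j$ is positive. With $r=|u|^2$, formula \eqref{curv} gives
\begin{gather*}
R_{w\bar ww\bar w}=-a_0+O(\eps),\qquad R_{u\bar uw\bar w}=-\frac{\eps\theta}{d}\,(rJ)'+O(\eps^2),\\
R_{u\bar uu\bar u}=-\eps J\,(\log J)_{u\bar u}+\eps^2b_0(u)+O(\eps^3),\\
R_{u\bar uu\bar w}=O(\eps^2),\qquad R_{u\bar wu\bar w}=O(\eps^2),\qquad R_{u\bar ww\bar w}=O(\eps),
\end{gather*}
where $b_0$ is continuous. Pass to a unitary frame, and let $\delta$ be the diagonal entry of $\xi$ in the direction of $u$. We find
\begin{equation}\label{Qeps}
Q(\xi)=\eps^{-1}\gamma(u)\,\delta^2+Q_0(u,\xi)+O(\sqrt\eps\,)|\xi|^2,\qquad\gamma=\frac{(\log J)_{u\bar u}}{J}\ge0,
\end{equation}
where $Q_0$ is continuous and independent of $\eps$.

The form $Q_0$ is positive definite on the subspace $\delta=0$, because $a_0$ and $\theta(rJ)'$ are positive. It is positive definite on all matrices if $|u|=1$, because there $\omega_j$ and $\omega_{j-1}$ have the same curvature. Since $\gamma>0$ for $|u|<1$, it follows that $Q_0(u,\xi)>0$ whenever $|\xi|=1$ and $\gamma(u)\delta^2=0$. By compactness, $Q_0$ is bounded below by a positive constant on a neighborhood of this set, while $\gamma\delta^2$ is bounded below by a positive constant on the complement of the neighborhood. So \eqref{Qeps} is positive definite for small $\eps$.
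\end{proof}

\subsection{The fibration over the Fermat curve}

\begin{proposition}\label{kummer pinch}
There is a constant $c>0$ such that $\Pin(X_m)\ge c\,(\log m)^{2/3}$ whenever $5$ divides $m$.
\end{proposition}

\begin{proof}
The roots of $x$ and $1-x$ define a holomorphic map $f_1$ from $X_m$ to the Fermat curve $C_m$ of degree $m$. The roots of $y$ and $1-y$ define a second such map $f_2$. A general fiber of $f_1$ is the cover of the $y$-line given by the roots of $y$, $1-y$ and $x-y$. It is connected of degree $m^3$, and $f_2$ maps it to $C_m$ with degree $m$. Hence the Gromov norm of its homology class is at least
\[
\nu=m\,\|[C_m]\|=2m^2(m-3).
\]
Let $\widehat f:\widehat X\to\widetilde C_m$ be the pull-back of $f_1$ to the universal cover of $C_m$. Then $\widehat X\to X_m$ is a connected regular cover with deck group $G=\pi_1(C_m)$. We verify the hypotheses of Proposition~\ref{growth}.

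The map $x:C_m\to\mathbb P^1$ has degree $m^2$, and it ramifies to order $m$ over $0,1,\infty$ and nowhere else. So the preimage $T$ of the segment $[0,1]$ in $\widetilde C_m$ is a graph of valence $m$, whose complementary regions are $2m$-gons. The group $G$ has $2m$ orbits of vertices on $T$.

Give each region the metric of a regular euclidean $2m$-gon. The cone angles are $(m-1)\pi$, so $\widetilde C_m$ becomes a ${\rm CAT}(0)$ space. An edge path which leaves at least two corners on either side at each interior vertex is a geodesic. There are $m-3$ ways to continue such a path, and distinct geodesics from a vertex $v_0$ have distinct endpoints. Thus at least $(m-3)^k$ vertices can be joined to $v_0$ by $k$ edges. It follows that there are a number $k_0$ and sets $S_k\subset G$, with at least $(m-3)^k/(2m)$ elements, such that for $g\in S_k$ the vertices $v_0$ and $gv_0$ are joined by at most $k+k_0$ edges.

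Fix, independently of $m$, a semialgebraic triangulation of $Y$ in which $x^{-1}([0,1])$ and the components of $\Delta$ are subcomplexes. Let $N_0$ be the number of $3$-simplices in $x^{-1}([0,1])$. The triangulation lifts to $X_m$ and to $\widehat X$. For a vertex $v$ of $T$, let $z_v$ be the simplicial $2$-cycle defined by the divisor $\widehat f^*(v)$. Then $gz_v=z_{gv}$, and $z_v$ projects to the class of a general fiber.

If $e$ is an edge from $v$ to $v'$, then $\widehat f$ is a fiber bundle over the interior of $e$. Its fibers converge as cycles to $z_v$ and $z_{v'}$ at the two ends. So the oriented sum $W_e$ of the $3$-simplices in $\widehat f^{-1}(e)$ satisfies
\[
\partial W_e=z_{v'}-z_v,\qquad|W_e|_1=N_0m^3 .
\]
Adding these chains along edge paths, we see that Proposition~\ref{growth} applies with $z=z_{v_0}$, $q=m-3$ and $A=N_0m^3$. Since $\nu/A\ge4/(5N_0)$, the assertion follows.
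\end{proof}

\begin{proof}[Proof of the main theorem]
For $n=2$, take $X=X_{5d}$ with $d$ large, and apply Propositions~\ref{kummer metric} and~\ref{kummer pinch}.

For $n\ge3$, let $X$ and $Z$ be as in Theorem~\ref{quotient}. By (B), applied to $Z$, and by the Gauss--Bonnet formula, $\|[Z]\|$ is at most a universal multiple of $\chi(Z)>0$. Proposition~\ref{pontryagin}, applied to $\beta=\iota_*[Z]$, now gives
\[
\frac{n+p^2}{3}\,\chi(Z)\le c_8\Pin(X)^2\,\chi(Z).
\]
Hence $\Pin(X)\ge c(n)\,p$, and it suffices to take the prime $p$ large.
\end{proof}

\emph{K\"ahler versus Riemannian pinching.}
Let $X$ be a cyclic cover of degree $d$ of a compact ball quotient of dimension $n\ge2$, totally branched along a smooth totally geodesic divisor. For every $d\ge2$, such covers exist with arbitrarily wide collars about the divisor, by \cite{ST22} and \cite[Theorem 3.1]{GH25}. If the collar is wide enough in terms of $d$ and $\eps$, then $X$ has a Riemannian metric with curvature in $[-4-\eps,-1]$, by \cite{Mi23}. In even dimension, Minemyer \cite{Mi25} used Chern numbers to show that these metrics are not K\"ahler for small $\eps$. In fact, in any dimension, \emph{every} K\"ahler metric on $X$ with curvature in $[-C,-1]$ has $C>d/2$.

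To see this, let $D\subset X$ be the ramification divisor and $N_D$ its normal bundle. The deck group splits $T_X|_D$ holomorphically as $T_D\oplus N_D$. In the notation of Theorem~\ref{quotient}, we have $c_1(T_D)=-n\eta$ and $c_1(N_D)=-\eta/d$, where $\eta$ is ample. Choose a smooth compact curve $S\subset D$.

The bisectional curvature of two unit vectors $U,V$ equals
\[
R(U,V,V,U)+R(U,iV,iV,U),
\]
and it lies in $[-2C,-1]$ because $1\le|U\wedge V|^2+|U\wedge iV|^2\le2$. Curvature decreases in holomorphic subbundles and increases in quotients. Viewing $N_D$ as a subbundle and $T_D$ as a quotient, we obtain
\[
-\frac{2\pi}{d}\,\eta[S]\le-{\rm area}(S),\qquad-2\pi n\,\eta[S]\ge-2C(n-1)\,{\rm area}(S).
\]
Together these inequalities give $C\ge\frac{nd}{2(n-1)}>\frac d2$.

\end{document}
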